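\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dH}{\,d\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\title{The isominwidth problem for width $\pi/2$ on the $n$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, the regular simplex of edge length $\tfrac\pi2$ is the unique minimizer of the volume among spherical convex bodies of minimal width at least $\tfrac\pi2$. This proves a conjecture of K.~Bezdek. We also obtain a stability version of optimal order. On the 2-sphere, we show that the optimal stability exponent of the isominwidth inequality for widths greater than $\tfrac\pi2$ is $\tfrac23$.
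\end{abstract}

\maketitle

\section{Introduction}

The isominwidth problem asks for the convex bodies of least volume among those of a given minimal width. In the Euclidean plane, P\'al \cite{Pal} showed that the answer is the regular triangle. In $\R^n$, $n\geq3$, the problem is open.

On the sphere $S^n$, the (minimal) width $w(K)$ of a convex body $K$ is the least breadth of a lune containing $K$. For $n=2$ the problem is solved, by Bezdek and Blekherman \cite{BB} for $w\leq\tfrac\pi2$ and by Freyer and Sagmeister \cite{FS} for $w>\tfrac\pi2$. We write $U_D$ for a Reuleaux triangle of width $D$, and $K^\circ$ for the polar of $K$.

\begin{theorem}[Bezdek--Blekherman, Freyer--Sagmeister]\label{thm:known}
Among the convex bodies of width $w$ in $S^2$, the area is minimized by the regular triangle if $w\leq\tfrac\pi2$, and by $U_{\pi-w}^\circ$ if $w>\tfrac\pi2$.
\end{theorem}

The two families of minimizers meet at $w=\tfrac\pi2$ in an octant of $S^2$. Its analog in $S^n$ is the regular simplex of edge length $\tfrac\pi2$,
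\[
T^n=S^n\cap[0,\infty)^{n+1}.
\]
K.~Bezdek \cite[Conjecture 1.6 of the arXiv version]{Bez} conjectured that for all $n\geq3$ this simplex has the least volume among bodies of constant width $\tfrac\pi2$. The best estimate that we are aware of is due to Hall, Prymak and Sujsuntinukul \cite{HPS}. They showed that such a body covers at least a fraction $(0.4317\ldots-o(1))^n$ of the sphere, whereas $T^n$ covers the fraction $2^{-(n+1)}$. Our main result proves the conjecture and solves the isominwidth problem for $w=\tfrac\pi2$ in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $K\subset S^n$ be a convex body with $w(K)\geq\tfrac\pi2$. Then
\[
\vol(K)\geq\vol(T^n)=2^{-(n+1)}\vol(S^n).
\]
Equality holds if and only if $K$ is congruent with $T^n$.
\end{theorem}

We derive this from an inequality for pairs of cones. Let $\gamma$ be the standard Gaussian measure on $\R^N$, and let $A^*=\{y\colon\langle x,y\rangle\geq0\text{ for all }x\in A\}$ be the dual of a cone $A$.

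\begin{theorem}\label{thm:cones}
Let $A,B\subseteq\R^N$ be closed convex cones with $A^*\subseteq B$. Then
\[
\gamma(A)\,\gamma(B)\geq2^{-N}\gamma(A\cap B).
\]
In particular, a closed convex cone $C\supseteq C^*$ satisfies $\gamma(C)\geq 2^{-N}$. Equality holds in this last inequality if and only if $C$ is congruent with $[0,\infty)^N$.
\end{theorem}

The proof shows that a normalized Gaussian correlation of $A$ and $B$ is monotone in the angle between two Gaussian vectors. Interpolating between correlated and independent Gaussian vectors is a classical device (cf.\ Slepian \cite{Sle}). Gaussian autocorrelation and Moreau's decomposition were already applied to the present problem in \cite{HPS}. Gaussian integration by parts for projections onto cones is used in the theory of conic intrinsic volumes \cite{GNP} and in the recent preprint \cite{OAI} on Mahler's conjecture. Our new ingredient is the identity in Proposition \ref{prop:monotone}, and its proof does not rely on the results of these papers.

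Let $\delta$ denote the Hausdorff distance. Freyer and Sagmeister \cite[Theorem 1.2]{FS} proved that Theorem \ref{thm:known} is stable of linear order for $w\leq\tfrac\pi2$; see Fodor and Sagmeister \cite{FoS} for ball convex bodies. At $w=\tfrac\pi2$ the same order holds in every dimension, and it cannot be improved.

\begin{theorem}\label{thm:stab}
For $n\geq2$ there is a constant $\cc_n>0$ with the following property. If $\varepsilon>0$ and $K\subset S^n$ is a convex body with $w(K)\geq\tfrac\pi2$ and $\vol(K)\leq\vol(T^n)+\varepsilon$, then $\delta(K,T)\leq\cc_n\varepsilon$ for some congruent copy $T$ of $T^n$.
\end{theorem}

For $n=2$ and $w>\tfrac\pi2$, a stability estimate of order $\varepsilon^{1/2}$ is given in \cite[Theorem 1.4]{FS}, together with examples showing that no exponent above $\tfrac23$ is possible. We close this gap.

\begin{theorem}\label{thm:twothirds}
For $w\in(\tfrac\pi2,\pi)$ there is a constant $\cc_w>0$ with the following property. If $\varepsilon>0$ and $K\subset S^2$ is a convex body with $w(K)=w$ and $\area(K)\leq\area(U_{\pi-w}^\circ)+\varepsilon$, then $\delta(K,U^\circ)\leq\cc_w\varepsilon^{2/3}$ for some Reuleaux triangle $U$ of width $\pi-w$.
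\end{theorem}

We do not determine the minimizers for $n\geq3$ and $w\neq\tfrac\pi2$. The limit $w\to0$ of that question is P\'al's problem in $\R^n$.

Section \ref{sec:prelim} collects the facts on spherical bodies and cones that we need. Theorems \ref{thm:main}, \ref{thm:cones} and \ref{thm:stab} are proven in Section \ref{sec:right}. In Section \ref{sec:large} we deduce a volume bound for $w>\tfrac\pi2$ in all dimensions and prove Theorem \ref{thm:twothirds}.

\section{Convexity on the sphere}\label{sec:prelim}

Throughout, $N=n+1$. We write $d(x,y)$ for the spherical distance and $B(x,r)$ for the closed spherical ball. A \emph{convex body} $K\subset S^n$ is a compact, geodesically convex set with non-empty interior that lies in an open hemisphere. Its positive hull $C=\pos K$ is a closed convex cone in $\R^N$, and
\begin{equation}\label{eq:gauss}
\gamma(C)=\vol(K)/\vol(S^n).
\end{equation}
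We put $K^*=C^*\cap S^n$, so that the polar body is $K^\circ=-K^*$.

\subsection{Width and duality}

For $u\neq\pm v$ in $S^n$, the set $\{x\in S^n\colon\langle x,u\rangle\geq0,\ \langle x,v\rangle\geq0\}$ is a \emph{lune} of \emph{breadth} $\pi-d(u,v)$. It contains $K$ exactly if $u,v\in K^*$. Hence the width of $K$ with respect to the supporting great sphere $u^\perp$, $u\in\partial K^*$, is $\pi-\max_{v\in K^*}d(u,v)$, and
\begin{equation}\label{eq:width}
w(K)=\pi-\diam K^*
\end{equation}
(cf.\ \cite{La15} and \cite[Section 2]{FS}). The body $K$ is \emph{of constant width} if its width is the same for all $u\in\partial K^*$. It is \emph{reduced} if every convex body properly contained in it has smaller minimal width.

\begin{lemma}\label{lem:width}
Let $K\subset S^n$ be a convex body and $C=\pos K$. Then $w(K)\geq\tfrac\pi2$ if and only if $C^*\subseteq C$.
\end{lemma}

\begin{proof}
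By \eqref{eq:width}, $w(K)\geq\tfrac\pi2$ means that $\langle u,v\rangle\geq0$ for all $u,v\in C^*$. This says that $C^*\subseteq C^{**}=C$.
\end{proof}

\subsection{Projections onto cones}\label{subsec:proj}

Let $C\subseteq\R^N$ be a closed convex cone and let $\Pi_C$ be the nearest point map of $C$. It is $1$-Lipschitz and positively homogeneous, and it is the gradient of the $C^1$ function $\tfrac12|\Pi_Cz|^2$. Moreau's decomposition \cite{Mor} states that
\begin{equation}\label{eq:moreau}
\Pi_Cz-z=\Pi_{C^*}(-z)\in C^*\qquad\text{and}\qquad\langle\Pi_Cz,\Pi_Cz-z\rangle=0.
\end{equation}

Suppose that $C$ has interior points, and let $\mathcal H$ be the $(N-1)$-dimensional Hausdorff measure. Then $\mathcal H$-almost every $x\in\partial C$ is \emph{regular}, that is, it has a unique inner unit normal $\nu_C(x)$. We have $\nu_C(x)\in C^*$ and $\langle x,\nu_C(x)\rangle=0$. Let $F\colon\R^N\to\R^N$ be Lipschitz, $p\in\R^N$ and $\varphi(x)=\exp(-\tfrac12|x|^2-\langle x,p\rangle)$. The divergence theorem for $\varphi F$ gives
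\begin{equation}\label{eq:div}
\int_C\big(\langle F(x),x+p\rangle-\dive F(x)\big)\varphi(x)\,dx=\int_{\partial C}\langle F(x),\nu_C(x)\rangle\varphi(x)\dH(x).
\end{equation}

For closed convex cones different from $\{0\}$, we write $C_k\to C$ if $C_k\cap S^n\to C\cap S^n$ in the Hausdorff metric. Every sequence of such cones has a convergent subsequence. If $C_k\to C$, then $\Pi_{C_k}\to\Pi_C$ locally uniformly, the indicator functions converge outside $\partial C$, and every compact subset of the interior of $C$ lies in $C_k$ for large $k$. In particular $\gamma(C_k)\to\gamma(C)$, and by \eqref{eq:moreau} the property $C_k^*\subseteq C_k$ passes to the limit.

\section{P\'al's problem for $w=\frac\pi2$}\label{sec:right}

\subsection{The isominwidth inequality in all dimensions}

Let $A,B\subseteq\R^N$ be closed convex cones with non-empty interior and $A^*\subseteq B$. For $\theta\in(0,\pi)$ we abbreviate $c=\cos\theta$ and $s=\sin\theta$, and we put
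\[
E_\theta(x,y)=\exp\big(-\tfrac12|x|^2-\tfrac12|y|^2-c\langle x,y\rangle\big),\qquad
[f]=\int_A\int_Bf(x,y)E_\theta(x,y)\,dy\,dx.
\]
Since $|c|<1$, the weight $E_\theta$ has Gaussian decay, locally uniformly in $\theta$. This justifies the differentiations and the changes in the order of integration below. We study the functions
\[
I(\theta)=[1]\qquad\text{and}\qquad\Phi(\theta)=\Big(\frac{s}{2\pi\theta}\Big)^NI(\theta).
\]

Let $\xi,\xi'$ be independent standard Gaussian vectors in $\R^N$. The pair $(\xi,-c\xi+s\xi')$ has density $(2\pi s)^{-N}E_\theta(x/s,y/s)$. As $A$ and $B$ are cones, rescaling gives
\[
\theta^N\Phi(\theta)=\mathbb P(\xi\in A,\ -c\xi+s\xi'\in B).
\]
Since $\gamma(\partial B)=0$, it follows that
\begin{equation}\label{eq:ends}
\Phi(\tfrac\pi2)=(\tfrac2\pi)^N\gamma(A)\gamma(B)\qquad\text{and}\qquad\lim_{\theta\nearrow\pi}\Phi(\theta)=\pi^{-N}\gamma(A\cap B).
\end{equation}

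For $t\in[0,\theta]$ and $(x,y)\in A\times B$ we define
\[
a=\sin(\theta-t),\quad b=\sin t,\quad z=ax-by,\quad X=\Pi_Az,\quad Y=X-z,
\]
and we consider the boundary integrals
\begin{align*}
\alpha(\theta,t)&=\int_{\partial A}\int_B\langle X,\nu_A(x)\rangle E_\theta(x,y)\,dy\dH(x),\\
\beta(\theta,t)&=\int_{\partial B}\int_A\langle Y,\nu_B(y)\rangle E_\theta(x,y)\,dx\dH(y).
\end{align*}
Both depend continuously on $(\theta,t)$. We have $X\in A$, and $Y\in A^*\subseteq B$ by \eqref{eq:moreau}. So both integrands are non-negative. This is the only place where the assumption $A^*\subseteq B$ enters.

\begin{prop}\label{prop:monotone}
Let $\psi(z)=\tfrac12|\Pi_Az|^2$. For all $\theta\in(0,\pi)$ we have
\begin{equation}\label{eq:key}
-\Phi'(\theta)=\frac{2}{\theta s}\Big(\frac{s}{2\pi\theta}\Big)^N\left(\int_0^\theta(b\alpha+a\beta)\,dt+s^3[\psi(-y)]\right).
\end{equation}
In particular, $\Phi$ is non-increasing.
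\end{prop}

\begin{proof}
Let $M=[\langle x,y\rangle]$. Then $I'=sM$, and therefore
\begin{equation}\label{eq:derivative}
-\Phi'(\theta)=\frac1{\theta s}\Big(\frac{s}{2\pi\theta}\Big)^N\big(N(s-\theta c)I-\theta s^2M\big).
\end{equation}
We apply \eqref{eq:div} in the variable $x$, with $p=cy$ and $F(x)=x$, and integrate over $y$. The boundary term vanishes. Doing the same with the roles of the variables exchanged, we get
\begin{equation}\label{eq:moments}
[|x|^2]=[|y|^2]=NI-cM.
\end{equation}

Now fix $t\in(0,\theta)$, so that $a,b>0$. Let $\tau=(\dive\Pi_A)(z)$, which is defined almost everywhere and bounded. Then $\dive_xX=a\tau$ and $\dive_yY=b(N-\tau)$. Applying \eqref{eq:div} to $X$ in the variable $x$, and to $Y$ in the variable $y$, yields
\[
\alpha=[\langle X,x+cy\rangle]-a[\tau]\qquad\text{and}\qquad
\beta=[\langle Y,y+cx\rangle]-bNI+b[\tau].
\]
The term $[\tau]$ cancels in $b\alpha+a\beta$. Substituting $Y=X-z$, we find
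\begin{equation}\label{eq:combination}
b\alpha+a\beta=\big[\langle X,(b+ac)x+(a+bc)y\rangle\big]-a[\langle z,y+cx\rangle]-abNI.
\end{equation}
The addition formulas give $b+ac=s\cos(\theta-t)$ and $a+bc=s\cos t$. Thus
\[
(b+ac)x+(a+bc)y=-s\,\partial_tz.
\]
Since $X=\nabla\psi(z)$, the first term on the right of \eqref{eq:combination} equals $-s\,\partial_t[\psi(z)]$. For the second term, \eqref{eq:moments} gives
\[
[\langle z,y+cx\rangle]=a\big(M+c[|x|^2]\big)-b\big([|y|^2]+cM\big)=a(s^2M+cNI)-bNI.
\]
So \eqref{eq:combination} becomes
\[
b\alpha+a\beta=-s\,\partial_t[\psi(z)]-a^2(s^2M+cNI).
\]

We integrate this over $t\in(0,\theta)$. At $t=0$ we have $z=sx\in A$, so $\psi(z)=\tfrac12s^2|x|^2$. At $t=\theta$ we have $\psi(z)=s^2\psi(-y)$. Moreover, $\int_0^\theta a^2\,dt=\tfrac12(\theta-sc)$. Using \eqref{eq:moments} once more, we arrive at
\begin{align*}
2\int_0^\theta(b\alpha+a\beta)\,dt+2s^3[\psi(-y)]&=s^3(NI-cM)-(\theta-sc)(s^2M+cNI)\\
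&=N(s-\theta c)I-\theta s^2M.
\end{align*}
Together with \eqref{eq:derivative}, this is \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
If $A$ or $B$ has empty interior, both sides of the first inequality vanish. Otherwise it follows from Proposition \ref{prop:monotone} and \eqref{eq:ends}.

Now let $C^*\subseteq C$. Then $C$ has interior points, since $C\subseteq u^\perp$ would imply $u\in C^*\subseteq u^\perp$ and so $u=0$. We may therefore take $A=B=C$ and divide by $\gamma(C)$ to obtain $\gamma(C)\geq2^{-N}$. An orthant attains this bound.

Conversely, suppose that $\gamma(C)=2^{-N}$. By \eqref{eq:ends}, $\Phi$ is constant on $[\tfrac\pi2,\pi)$, and \eqref{eq:key} gives $\alpha(\tfrac\pi2,\tfrac\pi4)=0$. As $\Pi_C$ is continuous and homogeneous, $\mathcal H$-almost every $x\in\partial C$ is regular and satisfies
\[
\langle\Pi_C(\lambda x-y),\nu_C(x)\rangle=0\qquad\text{for all }y\in C,\ \lambda>0.
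\]
Call these points \emph{good}. They are dense in $\partial C$.

Let $x$ be good and $\nu=\nu_C(x)$. The closure of $\{y-\lambda x\colon y\in C,\ \lambda>0\}$ is the tangent cone of $C$ at $x$. Since $x$ is regular, this is the half-space $\{\langle\cdot,\nu\rangle\geq0\}$. Hence,
\begin{equation}\label{eq:face}
\langle z,\nu\rangle\leq0\quad\Longrightarrow\quad\langle\Pi_Cz,\nu\rangle=0.
\end{equation}
Let $x'$ be another good point, with normal $\nu'$. We have $\langle\nu,\nu'\rangle\geq0$ because $C^*\subseteq C$. Assume that $\langle\nu,\nu'\rangle>0$. For large $\lambda$, the point $z=x'-\lambda\nu'$ satisfies $\langle z,\nu\rangle\leq0$ and $\Pi_Cz=x'$. By \eqref{eq:face}, $\langle x',\nu\rangle=0$. So $\nu$ is an inner normal at the regular point $x'$, which forces $\nu=\nu'$.

Thus the normals at good points form an orthonormal system $\nu_1,\dots,\nu_k$. The cone $C'=\{x\colon\langle x,\nu_i\rangle\geq0\text{ for all }i\}$ contains $C$, and $\partial C\subseteq\partial C'$ by the density of the good points. Since the interior of $C'$ is connected and meets $C$, we get $C=C'$. Then $2^{-k}=\gamma(C)=2^{-N}$, so $k=N$ and $C$ is an orthant.
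\end{proof}

Theorem \ref{thm:main} now follows from Theorem \ref{thm:cones}, Lemma \ref{lem:width} and \eqref{eq:gauss}.

\subsection{Stability of the isominwidth inequality for $w=\frac\pi2$}

In this subsection, $\cc_n$ stands for positive constants that depend only on $n$ and may change from line to line. The constants in the $O$-notation also depend only on $n$.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Since $\delta\leq\pi$, it is enough to consider small $\varepsilon$. Let $C=\pos K$ and $C_0=[0,\infty)^N$. By the compactness recalled in Section \ref{subsec:proj} and the equality case of Theorem \ref{thm:cones}, we may assume after a rotation that $\delta(K,T^n)\leq\eta$. Here $\eta>0$ is as small as we like, provided that $\varepsilon$ is small enough in terms of $\eta$ and $n$. The value of $\eta$ will depend only on $n$.

\medskip
\noindent\textbf{Step 1: Two systems of vectors in $C^*$.}
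Let $\mathbf 1=e_1+\dots+e_N$, $p_i=\mathbf 1-e_i$ and $q_j=\mathbf 1-\tfrac54e_j$. Fix a smooth function $\chi\colon\R^N\to[0,1]$ with $\chi(0)=1$ that vanishes for $|x|\geq\tfrac1{20}$. We define
\begin{align*}
u_i&=\int_{\partial C}\chi(y-p_i)\,\nu_C(y)\dH(y)=-\int_C\nabla\chi(y-p_i)\,dy,\\
v_j&=\int_{\R^N}\chi(z-q_j)\,(\Pi_Cz-z)\,dz.
\end{align*}
These vectors lie in $C^*$ and depend continuously on $C$. For $C=C_0$, both $u_i$ and $v_i$ are positive multiples of $e_i$.

\medskip
\noindent\textbf{Step 2: $0\leq\langle u_i,v_j\rangle\leq\cc_n\varepsilon$ for $i\neq j$.}
The lower bound holds because $C^*\subseteq C$. For the upper bound we use Proposition \ref{prop:monotone} with $A=B=C$. Let $\theta\in[\tfrac\pi2,\tfrac{2\pi}3]$ and $t\in[\tfrac\pi6,\tfrac\pi3]$, so that $a,b\in[\tfrac12,1]$.

Suppose that $|y-p_i|\leq\tfrac1{20}$ and $|z-q_j|\leq\tfrac1{20}$. The $j$-th coordinate of $z+by$ is at least $-\tfrac3{10}+\tfrac{19}{40}>\tfrac16$, and its other coordinates are at least $\tfrac9{10}$. Hence $x=(z+by)/a$ stays in a fixed compact subset of the interior of $C_0$. For small $\eta$, this set is contained in $C$. Moreover, $E_\theta(x,y)\geq\cc_n^{-1}$ for all these $x$ and $y$.

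The integrand of $\beta$ is non-negative. Multiplying it by $\chi(y-p_i)\chi(z-q_j)\leq1$ and substituting $z=ax-by$ for $x$, we obtain
\[
\beta(\theta,t)\geq\cc_n^{-1}\int_{\partial C}\int_{\R^N}\chi(y-p_i)\chi(z-q_j)\langle\Pi_Cz-z,\nu_C(y)\rangle\,dz\dH(y)=\cc_n^{-1}\langle u_i,v_j\rangle.
\]
By \eqref{eq:key}, it follows that $-\Phi'(\theta)\geq\cc_n^{-1}\langle u_i,v_j\rangle$ on $[\tfrac\pi2,\tfrac{2\pi}3]$. On the other hand, the monotonicity of $\Phi$, \eqref{eq:ends} and \eqref{eq:gauss} give
\[
\Phi(\tfrac\pi2)-\Phi(\tfrac{2\pi}3)\leq\pi^{-N}\gamma(C)\big(2^N\gamma(C)-1\big)\leq\cc_n\varepsilon.
\]
The claim follows.

\medskip
\noindent\textbf{Step 3: $K$ is close to a copy of $T^n$.}
Let $P$ be the matrix with columns $\hat u_i=u_i/|u_i|$, and let $R$ be the matrix with columns $v_j/\langle\hat u_j,v_j\rangle$. For small $\eta$, both are close to the identity matrix $\mathrm{Id}$. Step 2 says that $P^{\mathsf T}R=\mathrm{Id}+O(\varepsilon)$, so $R=P^{-\mathsf T}+O(\varepsilon)$. Therefore the Gram matrices $G=P^{\mathsf T}P$ and $G'=R^{\mathsf T}R$ satisfy
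\[
GG'=\mathrm{Id}+O(\varepsilon).
\]
All columns of $P$ and $R$ lie in $C^*\subseteq C$, so all entries of $G$ and $G'$ are non-negative. Also, $G'_{jj}\geq\tfrac12$. For $i\neq j$ we deduce
\[
0\leq\tfrac12G_{ij}\leq G_{ij}G'_{jj}\leq(GG')_{ij}=O(\varepsilon).
\]
Hence $G=\mathrm{Id}+O(\varepsilon)$. By the polar decomposition, there is an orthogonal matrix $Q$ with $P=Q+O(\varepsilon)$ and $P^{-\mathsf T}=Q+O(\varepsilon)$. Finally, $PC_0\subseteq C^*\subseteq C$ implies
\[
PC_0\subseteq C\subseteq(PC_0)^*=P^{-\mathsf T}C_0.
\]
This shows that $\delta(K,QT^n)\leq\cc_n\varepsilon$.
\end{proof}

The order of $\varepsilon$ in Theorem \ref{thm:stab} is optimal, as the following analog of the planar example in \cite[Section 3.2]{FS} shows.

\begin{prop}
For $0<\varepsilon<\tfrac\pi2$, let $K_\varepsilon\subset S^n$ be the simplex with vertices $e_1,\dots,e_n$ and $(\cos\varepsilon)e_{n+1}-(\sin\varepsilon)e_1$. Then $w(K_\varepsilon)=\tfrac\pi2$, $\vol(K_\varepsilon)=(1+\tfrac{2\varepsilon}\pi)\vol(T^n)$, and $\delta(K_\varepsilon,T)\geq\tfrac\varepsilon2$ for every congruent copy $T$ of $T^n$.
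\end{prop}

\begin{proof}
The simplex $K_\varepsilon$ contains $T^n$ and lies in the lune $\{x_2\geq0,\ x_{n+1}\geq0\}$, so its width is $\tfrac\pi2$. Its positive hull is the product of an orthant and a planar sector of angle $\tfrac\pi2+\varepsilon$, which gives the volume. The last claim follows from $\tfrac\pi2+\varepsilon\leq\diam K_\varepsilon\leq\diam T+2\delta(K_\varepsilon,T)$.
\end{proof}

\section{P\'al's problem for $w>\frac\pi2$}\label{sec:large}

\subsection{A lower bound in all dimensions}

Let $r_n$ be the radius of a ball in $S^n$ with the same volume as $T^n$. We have $r_n\to\tfrac\pi6$ as $n\to\infty$. The next estimate has the same form as the Gaussian bound in \cite{HPS} for $w>\tfrac\pi2$, with $\tfrac\pi6=\arcsin\tfrac12$ in the place of $\arcsin0.4317\ldots$. We do not claim that it is sharp for $w>\tfrac\pi2$.

\begin{prop}
A convex body $K\subset S^n$ of width $w\geq\tfrac\pi2$ has at least the volume of a ball of radius $r_n+\tfrac w2-\tfrac\pi4$.
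\end{prop}

\begin{proof}
Let $r=\tfrac w2-\tfrac\pi4$ and let $S$ be the closed $r$-neighbourhood of $K^*$. By \eqref{eq:width}, $\diam S\leq\tfrac\pi2$. So the cone $C=(\pos S)^*$ contains its dual, and $\vol(C\cap S^n)\geq\vol(T^n)$ by Theorem \ref{thm:cones}. Every point of $C\cap S^n$ has distance at most $\tfrac\pi2-r$ from every point of $K^*$. Hence $K$ contains the $r$-neighbourhood of $C\cap S^n$, and the claim follows from the spherical isoperimetric inequality.
\end{proof}

\subsection{Optimal stability on the 2-sphere}

We follow the strategy of \cite{FS} and compare $K$ with a reduced body $L\subseteq K$ of the same width $w$, which exists by Zorn's lemma. The following facts on $L$ are known.

\begin{prop}\label{prop:reduced}
Let $L\subset S^2$ be a reduced convex body of width $w\in(\tfrac\pi2,\pi)$.
\begin{enumerate}
\item $L$ is of constant width $w$, and $L^*$ is of constant width $\pi-w$.
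\item There is a Reuleaux triangle $U$ of width $\pi-w$ such that
\[
\delta(L,U^\circ)\leq\cc_w\big(\area(L)-\area(U^\circ)\big),
\]
where $\cc_w>0$ depends only on $w$.
\end{enumerate}
\end{prop}

Item (1) is due to Lassak and to Han and Wu; see \cite[Section 2]{FS}. Item (2) is obtained in the proof of \cite[Theorem 1.4]{FS}. It follows from the identity
\[
\area(L)-\area(U^\circ)=\cot(\tfrac w2)\big(\area(L^\circ)-\area(U)\big),
\]
the linear stability of the spherical Blaschke--Lebesgue inequality due to B\"or\"oczky and Sagmeister \cite{BoS}, and the fact that polarity preserves Hausdorff distances below $\tfrac\pi2$.

The loss in the exponent in \cite{FS} occurs in the estimate for $\delta(K,L)$. To avoid it, we use that a ball of fixed radius touches $L$ from the inside at every boundary point. This was observed by Lassak and Musielak \cite{LM}, and we include the short argument.

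\begin{lemma}\label{lem:cap}
Let $L\subset S^2$ be a reduced convex body of width $w\in(\tfrac\pi2,\pi)$, and let $K\supseteq L$ be a convex body. Then
\[
\delta(K,L)^{3/2}\leq\cc_w\big(\area(K)-\area(L)\big),
\]
where $\cc_w>0$ depends only on $w$.
\end{lemma}

\begin{proof}
Let $\rho=w-\tfrac\pi2$, $C=\pos L$ and $p\in\partial L$. Since $L^*$ is of constant width $\pi-w$, we have $\max_{x\in L}d(p,x)=w$. Thus $|\Pi_C(-p)|=-\cos w$, and \eqref{eq:moreau} gives $|\Pi_{C^*}p|=\sin w=\cos\rho$. So there is $q\in L^*$ with $d(p,q)=\rho$. As $\diam L^*+\rho=\tfrac\pi2$, we have $B(q,\rho)\subseteq L$.

We may assume that $K\neq L$. Choose $x_0\in K$ with $d(x_0,L)=\delta(K,L)$, and let $p\in L$ be a nearest point to $x_0$. Put $h_0=\tfrac12(\pi-w)$ and
\[
h=\min\{\delta(K,L),h_0\}\geq\tfrac{h_0}\pi\,\delta(K,L).
\]
Let $x\in K$ be the point of the segment $[p,x_0]$ at distance $h$ from $p$. Then $p$ is also a nearest point of $L$ to $x$. Hence the great circle $\ell$ through $p$ orthogonal to $[p,x]$ supports $L$. It is therefore tangent to the ball $B(q,\rho)$ found above, and $d(q,x)=\rho+h\leq\rho+h_0<\tfrac\pi2$.

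We apply the gnomonic projection centered at $q$. The ball becomes a disk of radius $r=\tan\rho$, and $x$ becomes a point at distance $r'=\tan(\rho+h)\geq r+h$ from its center. The tangent line corresponding to $\ell$ cuts off a triangle from the convex hull of the disk and this point. The triangle has height $r'-r$ and Euclidean area
\[
\frac{r\,(r'-r)^2}{\sqrt{r'^2-r^2}}=\frac{r\,(r'-r)^{3/2}}{\sqrt{r'+r}}\geq\frac{\tan\rho}{\sqrt{2\tan(\rho+h_0)}}\,h^{3/2}.
\]
The interior of its preimage lies in $K\setminus L$. On the triangle, the density of the spherical area is at least $\cos^3(\rho+h_0)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twothirds}]
Since $\delta\leq\pi$, we may assume that $\varepsilon\leq1$. Let $L\subseteq K$ be reduced with $w(L)=w$. By Theorem \ref{thm:known},
\[
\area(U_{\pi-w}^\circ)\leq\area(L)\leq\area(K)\leq\area(U_{\pi-w}^\circ)+\varepsilon.
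\]
Lemma \ref{lem:cap} and Proposition \ref{prop:reduced} yield a Reuleaux triangle $U$ of width $\pi-w$ with
\[
\delta(K,U^\circ)\leq\delta(K,L)+\delta(L,U^\circ)\leq(\cc_w\varepsilon)^{2/3}+\cc_w\varepsilon\leq\cc_w'\varepsilon^{2/3}.\qedhere
\]
\end{proof}

The exponent $\tfrac23$ is optimal by the examples at the end of \cite[Section 4.2]{FS}. For small $h>0$, these are bodies of width $w$ whose area exceeds the minimum by $O(h^{3/2})$, and whose Hausdorff distance from every minimizer is at least a constant times $h$.

\begin{thebibliography}{99}

\bibitem{Bez} K.~Bezdek, \emph{Illuminating spindle convex bodies and minimizing the volume of spherical sets of constant width}, Discrete Comput. Geom. 47 (2012), 275--287; arXiv:1102.1194.

\bibitem{BB} K.~Bezdek, G.~Blekherman, \emph{Danzer--Gr\"unbaum's theorem revisited}, Period. Math. Hungar. 39 (1999), 7--15.

\bibitem{BoS} K.~J.~B\"or\"oczky, \'A.~Sagmeister, \emph{Convex bodies of constant width in spaces of constant curvature and the extremal area of Reuleaux triangles}, Studia Sci. Math. Hungar. 59 (2022), 244--273.

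\bibitem{FoS} F.~Fodor, \'A.~Sagmeister, \emph{Optimal stability of P\'al's isominwidth inequality for ball convex bodies in planes of constant curvature}, arXiv:2606.02882.

\bibitem{FS} A.~Freyer, \'A.~Sagmeister, \emph{The isominwidth problem on the 2-sphere}, arXiv:2411.11462.

\bibitem{GNP} L.~Goldstein, I.~Nourdin, G.~Peccati, \emph{Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula}, Ann. Appl. Probab. 27 (2017), 1--47.

\bibitem{HPS} A.~Hall, A.~Prymak, C.~Sujsuntinukul, \emph{Exponential bounds for the spherical Blaschke--Lebesgue problem}, arXiv:2606.30960.

\bibitem{La15} M.~Lassak, \emph{Width of spherical convex bodies}, Aequationes Math. 89 (2015), 555--567.

\bibitem{LM} M.~Lassak, M.~Musielak, \emph{Spherical bodies of constant width}, Aequationes Math. 92 (2018), 627--640.

\bibitem{Mor} J.-J.~Moreau, \emph{D\'ecomposition orthogonale d'un espace hilbertien selon deux c\^ones mutuellement polaires}, C. R. Acad. Sci. Paris 255 (1962), 238--240.

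\bibitem{OAI} OpenAI, \emph{The Mahler conjecture for general convex bodies}, preprint (2026), github.com/openai/math.

\bibitem{Pal} J.~P\'al, \emph{Ein Minimumproblem f\"ur Ovale}, Math. Ann. 83 (1921), 311--319.

\bibitem{Sle} D.~Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. 41 (1962), 463--501.

\end{thebibliography}

\end{document}
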